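\documentclass[11pt]{amsart}

\usepackage{a4wide, amsmath, amssymb, amsthm}
\usepackage{hyperref}

\allowdisplaybreaks[2]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\hB}{\widehat{B}}
\renewcommand{\epsilon}{\varepsilon}

\title[State-dependent delay and fractional noise]{Differential equations with state-dependent delay \\ driven by fractional Brownian motion: \\ the critical Hurst index $3/4$}
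\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Differential equations with state-dependent delays of threshold type and multiplicative fractional noise are shown to have a phase transition at the Hurst index $H=3/4$. For $H\geq 3/4$, almost every sample path of the noise gives rise to exactly one solution, in any dimension and without ellipticity, and the It\^o--Lyons map is continuous at that path. For $1/2\leq H<3/4$, a scalar elliptic equation whose diffusion coefficient depends on such a delay has no strong solution and pathwise uniqueness fails, however smooth the coefficients are. The main tool is a pathwise estimate which turns oscillatory integrals against fractional Brownian motion into It\^o integrals.
\end{abstract}

\maketitle

\section{Introduction}

Delay differential equations model systems that react to their own past. In many applications the delay is generated by the dynamics: an individual matures, or a parcel of material leaves a pipe, once it has covered a fixed distance at a speed that depends on the state of the system. Such \emph{threshold delays} are one of the basic classes of state-dependent delays, and their deterministic theory is well developed, see~\cite{Smi93,HKWW06}. Background on stochastic equations with memory can be found in~\cite{Moh84}.

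Young integration and Lyons' theory of rough paths~\cite{Lyo98} solve a stochastic equation for each sample of the noise separately. They represent the solution as a continuous function of the (possibly enhanced) noise, the It\^o--Lyons map. For constant delays this was achieved in~\cite{FR06,NNT08}. Kwossek, Neuenkirch and Pr\"omel~\cite{KNP25} developed a general theory of rough functional differential equations, which covers constant and time-dependent delays and recovers It\^o equations with constant delay. Rovira~\cite{Rov26} recently allowed the delay to be a given random process. In all of these works, the delay is prescribed before the equation is solved.

This paper determines when the pathwise approach extends to delays generated by the solution. We consider
\begin{equation}\label{eq: intro}
\d Y_t=b(Y_t,Y_{a_t})\dd t+\sigma(Y_t,Y_{a_t})\dd B_t,\qquad \int_{a_t}^t\gamma(Y_u)\dd u=1,
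\end{equation}
where $B$ is a fractional Brownian motion with Hurst index $H\in[\frac12,1)$, the coefficients are smooth and bounded, and $\gamma$ is bounded away from zero. For $H>\frac12$ this is a Young equation, and solutions exist for every sample path. We prove that for $H\geq\frac34$ there is almost surely only one solution, even among anticipating ones, and that it depends continuously on the data (Theorem~\ref{thm: uniqueness} and Corollary~\ref{cor: continuity}). This holds for systems with several delays and with degenerate noise.

The exponent $\frac34$ is sharp. If $H<\frac34$, then \emph{every} scalar elliptic equation with $\gamma'(x)\partial_z\sigma(x,z)\not\equiv0$ is ill-posed on time intervals longer than the maximal delay: it has weak solutions but no strong solution, and pathwise uniqueness fails (Theorem~\ref{thm: non-uniqueness}, Corollary~\ref{cor: dichotomy} and Theorem~\ref{thm: Ito}). Hence no adapted enhancement of the noise admits a non-anticipative solution map. For example, if $\frac12<H<\frac34$, then
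\begin{equation}\label{eq: example}
\d Y_t=(2+\tanh Y_{a_t})\dd B_t,\qquad \int_{a_t}^t(2+\tanh Y_u)\dd u=1,\qquad Y|_{[-1,0]}=0,
\end{equation}
has more than one solution on $[0,2]$ for almost every path of $B$. The case $H<\frac12$ is not treated here.

The exponent has the following origin. Given the past, the diffusion coefficient is a function of the delayed time with H\"older regularity about $H$. Since the delayed time moves at a positive speed, the fractional integral of order $H-\frac12$ that defines $B$ can be transferred to this function (Proposition~\ref{prop: transfer}). The equation then resembles an It\^o equation with a coefficient of regularity $\mu=2H-\frac12$, and $\mu=1$ means $H=\frac34$. If $\mu<1$, the difference $U$ of two solutions and the difference $D$ of their delays behave, up to constants, like
\begin{equation}\label{eq: model}
\d D_t=U_t\dd t,\qquad \d U_t=|D_t|^{\mu}\dd W_t.
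\end{equation}
Gomez, Lee, Mueller, Neuman and Salins~\cite{GLMNS17} showed that solutions to~\eqref{eq: model} can leave the origin.

The existing results on path-dependent rough equations do not apply to~\eqref{eq: intro}. They require Lipschitz continuity on controlled paths~\cite{KNP25}, differentiability in the sense of Dupire~\cite{Ana23,GL26}, or a memory term of bounded variation~\cite{Aid24}. Uniqueness for fractional equations with H\"older diffusion coefficient is proven by Matsuda and Mayorcas~\cite{MM23} under ellipticity, whereas the irregular variable in~\eqref{eq: intro} carries no noise. For It\^o equations with state-dependent delay, existence and approximation are studied in~\cite{KW04,Akh19}. We are not aware of an earlier result on pathwise uniqueness for~\eqref{eq: intro}, positive or negative. Equations without strong solutions go back to Tsirelson~\cite{Tsi75} and Barlow~\cite{Bar82}, see~\cite{HR26} for recent sharp examples. Their coefficients are irregular by construction, while in~\eqref{eq: intro} the irregularity is produced by the solution.

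\medskip

\noindent\textbf{Organization of the paper:} Section~\ref{sec: well-posed} contains the well-posedness theory for $H\geq\frac34$. Section~\ref{sec: ill-posed} proves ill-posedness for $\frac12<H<\frac34$, and Section~\ref{sec: Ito} deals with It\^o equations. Two estimates for fractional Brownian motion are proven in Appendix~\ref{sec: appendix}.

\section{Existence, uniqueness and continuity}\label{sec: well-posed}

We first fix the notation and the notions of solution.

\subsection{Essentials on Young integration and fractional Brownian motion}

Let $T>0$. For a path $X$ we write $X_{s,t}:=X_t-X_s$, and $\|X\|_{\beta,I}$, or just $\|X\|_\beta$, for its $\beta$-H\"older seminorm on an interval $I$. The symbol $\lesssim$ stands for an inequality up to a multiplicative constant. If $\beta+\beta'>1$, the Young integral satisfies
\begin{equation}\label{eq: Young}
\Big|\int_s^tG_u\dd X_u-G_sX_{s,t}\Big|\lesssim\|G\|_{\beta',[s,t]}\|X\|_{\beta,[s,t]}|t-s|^{\beta+\beta'},
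\end{equation}
see~\cite[Chapter~6]{FV10}. Being a limit of Riemann sums, a Young integral of an adapted process against Brownian motion agrees with the It\^o integral.

Until Section~\ref{sec: Ito}, let $H\in(\frac12,1)$. We set
\begin{equation*}
\nu:=H-\tfrac12,\qquad K(x):=\Gamma(\nu)^{-1}x^{\nu-1}\1_{\{x>0\}}.
\end{equation*}
Let $W$ be a two-sided $d$-dimensional Brownian motion with respect to a filtration $(\cF_t)_{t\in\R}$ satisfying the usual conditions. That is, the increments of $W$ before time $t$ are $\cF_t$-measurable and those after $t$ are independent of $\cF_t$. The Mandelbrot--van Ness formula
\begin{equation}\label{eq: MvN}
B_0=0,\qquad B_{s,t}=\int_\R\Big(\int_s^tK(u-x)\dd u\Big)\dd W_x
\end{equation}
defines a fractional Brownian motion; its normalization plays no role. On compact intervals, $B$ has almost surely a multiple of $x^H\sqrt{\log(e+1/x)}$ as a modulus of continuity.

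For $\lambda\geq1$, let $E_\lambda$ be the space of bounded continuous functions on $\R$ with Fourier transform supported in $\{\lambda/2\leq|\cdot|\leq2\lambda\}$, with the supremum norm. If $\mathfrak m$ is smooth near $\{1/2\leq|\cdot|\leq2\}$, the Fourier multiplier $\mathfrak m(\cdot/\lambda)$ is bounded on $E_\lambda$, uniformly in $\lambda$, see~\cite[Chapter~2]{BCD11}. In particular, the derivatives and primitives $\partial^n\psi\in E_\lambda$, $n\in\mathbb Z$, of $\psi\in E_\lambda$ satisfy $\|\partial^n\psi\|_\infty\lesssim\lambda^n\|\psi\|_\infty$. Splitting the integral at $x=1/\lambda$ and integrating by parts shows that the improper integral
\begin{equation}\label{eq: Weyl}
\cI\psi(\alpha):=\int_0^\infty K(x)\psi(\alpha+x)\dd x\qquad\text{satisfies}\qquad\|\cI\psi\|_\infty\lesssim\lambda^{-\nu}\|\psi\|_\infty.
\end{equation}
A bounded H\"older function $g$ has a Littlewood--Paley decomposition $g=\sum_{j\geq0}g_j$, whose partial sums are mollifications of $g$, and $g_j\in E_{2^j}$ for $j\geq1$. If $g$ has the modulus of continuity $\varpi(x)=x^\beta$ or $\varpi(x)=x^\beta\sqrt{\log(e+1/x)}$, then $\|g_j\|_\infty\lesssim\varpi(2^{-j})$ for $j\geq1$.

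The following assumption is in force throughout the paper.

\begin{assumption}\label{ass: standing}
Let $0<r_0\leq r$. The initial path $y\colon[-r,0]\to\R^k$ is Lipschitz continuous, $f=(b,\sigma)\in C^3_b(\R^{k(\ell+1)};\R^{k\times(1+d)})$, and $\gamma=(\gamma^1,\dots,\gamma^\ell)\in C^3_b(\R^k;[1/r,1/r_0]^\ell)$.
\end{assumption}

For a continuous path $Y$ on $[-r,T]$, let $\Theta^i_t:=\int_0^t\gamma^i(Y_u)\dd u$. For $t\in[0,T]$ define
\begin{equation*}
a^i_t:=(\Theta^i)^{-1}(\Theta^i_t-1)\in[t-r,t-r_0],\qquad F_t(Y):=f(Y_t,Y_{a^1_t},\dots,Y_{a^\ell_t}).
\end{equation*}
Note that $\dot a^i_t=\gamma^i(Y_t)/\gamma^i(Y_{a^i_t})$, and that a constant $\gamma^i$ gives a constant delay. With $X_t:=(t,B_t)$, we study
\begin{equation}\label{eq: main}
Y_t=y_0+\int_0^tF_u(Y)\dd X_u,\quad t\in[0,T],\qquad Y|_{[-r,0]}=y.
\end{equation}
For a fixed $\beta$-H\"older path $X$ with $\beta>\frac12$, a \emph{solution} is a path $Y$ which is H\"older continuous with an exponent larger than $1-\beta$ and satisfies~\eqref{eq: main}. It is then $\beta$-H\"older continuous. A \emph{weak solution} is a pair $(Y,W)$ on some filtered probability space such that $Y$ is adapted and almost surely a solution. It is \emph{strong} if $Y$ is adapted to the augmented filtration of $W$. \emph{Pathwise uniqueness} means that two weak solutions with the same filtration and the same $W$ coincide.

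Suppose that $Y$ is known up to a time $s\geq0$. Let $\xi^i:=Y\circ(\Theta^i)^{-1}$ on $[\Theta^i_{-r},\Theta^i_s]$, extended to $\R$ by its boundary values, and write $\xi(\alpha):=(\xi^1(\alpha^1),\dots,\xi^\ell(\alpha^\ell))$. We call $\xi$ the \emph{history} at time $s$. With $A^i:=\Theta^i-1$, equation~\eqref{eq: main} on $[s,s+r_0]$ is equivalent to the \emph{frozen system}
\begin{equation}\label{eq: frozen}
\d Y_t=f(Y_t,\xi(A_t))\dd X_t,\qquad \d A_t=\gamma(Y_t)\dd t
\end{equation}
for $Z:=(Y,A)$.

\subsection{Existence and uniqueness}

Existence follows from a standard compactness argument.

\begin{proposition}\label{prop: existence}
Let $\beta\in(\frac12,1)$.
\begin{itemize}
\item[(i)] For every $\beta$-H\"older path $X$, equation~\eqref{eq: main} has a solution. All solutions satisfy $\|Y\|_\beta\leq C$, where $C$ depends on $X$ only through a bound on $\|X\|_\beta$. For solutions to~\eqref{eq: frozen}, the same holds with $C$ depending also on a bound on $\|\xi\|_\beta$, and
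\begin{equation}\label{eq: Euler}
\big|Z_{t,t'}-\big(f(Y_t,\xi(A_t))X_{t,t'},\,\gamma(Y_t)(t'-t)\big)\big|\leq C|t'-t|^{2\beta}.
\end{equation}
\item[(ii)] Let $(X^n,y^n,f^n,\gamma^n)\to(X,y,f,\gamma)$ uniformly, where $\sup_n\|X^n\|_\beta<\infty$ and Assumption~\ref{ass: standing} holds uniformly in $n$. Then every sequence of corresponding solutions has a subsequence converging uniformly to a solution to~\eqref{eq: main}.
\item[(iii)] For every $H\in(\frac12,1)$, there exists a weak solution to~\eqref{eq: main}.
\end{itemize}
\end{proposition}

\begin{proof}
For $x\leq1$, let $P(x)$ be the supremum of $|Y_{t,t'}|/|t'-t|^\beta$ over $t,t'\in[-r,T]$ with $0<t'-t\leq x$. Since $\dot a^i\leq r/r_0$, the same quantity for $F(Y)$ is at most a multiple of $P(x)$. Hence~\eqref{eq: Young} gives $P(x)\lesssim1+\|X\|_\beta(1+x^\beta P(x))$, and choosing $x$ small bounds $\|Y\|_\beta$. The frozen system is treated in the same way, and~\eqref{eq: Euler} follows from~\eqref{eq: Young}.

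The bound also holds, uniformly in $n$, for the recursively defined paths
\begin{equation*}
Y^n_t:=y_0+\int_0^tF_{(u-1/n)\vee0}(Y^n)\dd X_u.
\end{equation*}
The map $(Y,f,\gamma)\mapsto F(Y)$ is continuous for uniform convergence. Young integrals converge if integrands and integrators converge uniformly with bounded $\beta$-H\"older seminorms. Thus (i) and (ii) follow from the Arzel\`a--Ascoli theorem.

For (iii), take $\beta<H$. The laws of $(Y^n,W,B)$ are tight, and every limit point solves~\eqref{eq: main}, by Skorokhod's representation theorem. The increments of $W$ after time $t$ are independent of $(Y^n_u,W_u)_{u\leq t}$, and this property passes to the limit. So $W$ is a Brownian motion for the filtration generated by $(Y,W)$.
\end{proof}

A perturbation of $Y$ of size $\epsilon$ moves $a_t$ by about $\epsilon$, and therefore $Y_{a_t}$ by about $\epsilon^H$. Thus $F$ is not Lipschitz continuous for any $H<1$. Nevertheless, we have the following result.

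\begin{theorem}\label{thm: uniqueness}
Let $H\in[\frac34,1)$. Then, for almost every sample path of $B$, equation~\eqref{eq: main} has exactly one solution. This solution is adapted to the augmented filtration of $(B_t)_{t\in[0,T]}$.
\end{theorem}

For deterministic integrands, an integral against $B$ is the integral of a fractional primitive against $W$, see~\cite{PT00}. The next proposition is an approximate version of this identity for oscillating integrands with an arbitrary phase. The new integrand at time $u$ involves the phase and the amplitude only at time $u$, so that adaptedness is preserved. For a path $\psi\colon[s,t]\to E_\lambda$ we write
\begin{equation*}
[\psi]_\beta:=\sup_u\|\psi_u\|_\infty+\sup_{u\neq u'}\frac{\|\psi_u-\psi_{u'}\|_\infty}{|u-u'|^\beta}.
\end{equation*}

\begin{proposition}\label{prop: transfer}
Let $\frac12<\beta<H<1$, $\kappa>0$ and $R\geq1$. There exists an almost surely finite random variable $\Lambda=\Lambda(W)$ with the following property. For all $\lambda\geq1$ and $0\leq s<t\leq T$, every path $\psi\colon[s,t]\to E_\lambda$ with $[\psi]_\beta<\infty$, and every $A\in C^1([s,t];\R)$ whose derivative $v$ satisfies $1/R\leq v\leq R$ and $\|v\|_\beta\leq R$, we have
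\begin{align*}
&\Big|\int_s^t\psi_u(A_u)\dd u\Big|+\Big|\int_s^t\psi_u(A_u)\dd B_u-\int_s^tv_u^{-\nu}\,\cI\psi_u(A_u)\dd W_u\Big|\\
&\quad\leq\Lambda\,[\psi]_\beta\,\lambda^\kappa\big(\lambda^{-H}+(t-s)\lambda^{1-H-\beta}\big),
\end{align*}
where all integrals are Young integrals.
\end{proposition}

The proof is given in Appendix~\ref{sec: appendix}. We use the proposition to bound the derivatives of approximating flows. Uniqueness then follows by comparing an arbitrary solution with these flows, an idea taken from the work on path-by-path uniqueness by Davie~\cite{Dav07} and Shaposhnikov~\cite{Sha16}.

\begin{proof}[Proof of Theorem~\ref{thm: uniqueness}]
\emph{Step~1: Reduction to the frozen system.} Suppose that the assertion holds up to a deterministic time $s_0\geq0$. It suffices to prove it on $[s_0,(s_0+r_0)\wedge T]$, and all times below lie in this interval. The history $\xi$ at time $s_0$ is $\cF_{s_0}$-measurable. By~\eqref{eq: Young}, it inherits the modulus of continuity of $B$. The condition $H\geq\frac34$ is equivalent to $H\geq1-\nu$. Hence $\xi$ has the modulus $C_\xi x^{1-\nu}\sqrt{\log(e+1/x)}$ for some $\cF_{s_0}$-measurable $C_\xi<\infty$, and
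\begin{equation}\label{eq: blocks}
\|(\xi^i_j)'\|_\infty\lesssim C_\xi\sqrt j\,2^{j\nu},\qquad\|\cI(\xi^i_j)'\|_\infty\lesssim C_\xi\sqrt j,\qquad j\geq1.
\end{equation}

Fix $\beta\in(\frac12,1-\nu)$, $\eta\in(1-\beta,\frac12)$ and $0<\kappa<\frac12(\frac12-\eta)$. Let $\xi^{(n)}:=\sum_{j\leq n}\xi_j$, and let $\phi^n_{s,t}$ be the flow of~\eqref{eq: frozen} with $\xi^{(n)}$ in place of $\xi$. It is continuously differentiable in the initial point, see~\cite[Chapter~11]{FV10}. By Proposition~\ref{prop: existence}, the $\beta$-H\"older seminorms of its trajectories are bounded in terms of $C_\xi$ and $\|X\|_{H-\kappa}$, uniformly in $n$ and in the starting point. So Proposition~\ref{prop: transfer} applies to their components $A^i$. Up to a null set, the sample space is a countable union of events $\Omega_0$ on which $C_\xi$, $\|X\|_{H-\kappa}$ and the corresponding $\Lambda$ are bounded. We fix one of them and let constants depend on these bounds. Replacing $\xi$ by zero where $C_\xi$ exceeds its bound, we may assume that $C_\xi$ is bounded everywhere.

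\emph{Step~2: The linearized equation.} Let $(Y,A)=\phi^n_{s,\cdot}(x)$ for deterministic $s$ and $x$. Every directional derivative $(U,D)$ with respect to $x$ solves
\begin{equation}\label{eq: linearized}
\d U=(\d J)U+\sum_{i=1}^\ell D^i\dd L^i,\qquad\d D=\nabla\gamma(Y)U\dd t.
\end{equation}
Here, with $\partial_0,\dots,\partial_\ell$ denoting the derivatives in the $\ell+1$ arguments of $f$,
\begin{equation*}
J:=\int_s^\cdot\partial_0f(Y,\xi^{(n)}(A))\dd X,\qquad L^i:=\sum_{j=0}^nL^i_j,\qquad L^i_j:=\int_s^\cdot\partial_if(Y,\xi^{(n)}(A))\,(\xi^i_j)'(A^i)\dd X.
\end{equation*}
On $\Omega_0$ we have $\|J\|_\beta+\|L^i_0\|_\beta\lesssim1$. For $j\geq1$, the entries of the integrand of $L^i_j$ have the form $\psi_u(A^i_u)$ with $\psi_u\in E_{2^j}$ and $[\psi]_\beta\lesssim\sqrt j\,2^{j\nu}$. We compare $L^i_j$ with the martingale
\begin{equation*}
M^i_j:=\int_s^\cdot\gamma^i(Y)^{-\nu}\,\partial_i\sigma(Y,\xi^{(n)}(A))\,\cI(\xi^i_j)'(A^i)\dd W,
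\end{equation*}
whose integrand is bounded by $C\sqrt j$, due to~\eqref{eq: blocks}.

Consider increments over an interval of length $h\leq1$. If $2^jh\leq1$, then by~\eqref{eq: Young} the increment of $L^i_j$ is at most $C\sqrt j\,2^{j\nu}h^{H-\kappa}$. If $2^jh>1$, then by Proposition~\ref{prop: transfer} the increment of $L^i_j-M^i_j$ is at most
\begin{equation*}
C\sqrt j\,2^{j\kappa}\big(2^{-j/2}+h\,2^{j(1/2-\beta)}\big).
\end{equation*}
Since $\kappa<\beta-\frac12$, these bounds sum to at most $Ch^{1/2-2\kappa}\leq Ch^\eta$. Hence, on $\Omega_0$, for every interval $I$ of length at most one,
\begin{equation}\label{eq: L bound}
\|L\|_{\eta,I}\lesssim1+\sum_{i=1}^\ell\sum_{j=1}^n\|M^i_j\|_{\eta,I}.
\end{equation}

\emph{Step~3: Moments of the derivative.} Suppose that $h^\beta\|J\|_\beta+h^{1+\eta}\|L\|_\eta\leq\epsilon$ on an interval $[t,t+h]$, and let $P:=\sup|U|+h^\eta\|U\|_\eta$ on that interval. Then $D$ is $CP$-Lipschitz there. As $\beta+\eta>1$, we obtain from~\eqref{eq: Young} and~\eqref{eq: linearized} that
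\begin{equation*}
P\leq|U_t|+C\epsilon\,(P+|D_t|/h).
\end{equation*}
For a small constant $\epsilon$, the quantity $|U|+|D|/h$ therefore grows on $[t,t+h]$ at most by a constant factor.

Now let $I$ have length at most $1/n$, and set $\Xi_I:=n^{-1-\eta}\sum_{i,j}\|M^i_j\|_{\eta,I}$. By~\eqref{eq: L bound}, the preceding estimate applies with $h=1/(nm)$ for an integer $m\lesssim1+\Xi_I$. So, on $\Omega_0$, the quantity $|U|+n|D|$ grows on $I$ at most by the factor $mC^m\leq\exp(C(1+\Xi_I))$.

By the Dambis--Dubins--Schwarz theorem, the $\eta$-H\"older seminorm on $I$ of each component of $M^i_j$ is at most $C\sqrt n\,n^{\eta-1/2}$ times that of a Brownian motion on $[0,1]$ which is independent of $\cF_{\min I}$. Thus $\Xi_I$ is bounded by a constant times an average of such seminorms. By Jensen's inequality and Fernique's theorem, $\E[\exp(\theta\Xi_I)\,|\,\cF_{\min I}]\leq C_\theta$ for all $\theta>0$, uniformly in $n$. Covering $[s,t]$ by at most $n(t-s)+1$ such intervals, we get, for every $p\geq1$,
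\begin{equation}\label{eq: Jacobian}
\sup_x\E\big[|\nabla\phi^n_{s,t}(x)|^p\1_{\Omega_0}\big]\leq n^pC_p^{\,n(t-s)+1}.
\end{equation}

\emph{Step~4: Uniqueness.} Choose $p$ so large that $\rho:=1-(k+\ell)/p$ satisfies $2\beta\rho>1+4/p$. Choose $t_*>0$ such that the right-hand side of~\eqref{eq: Jacobian} is $O(2^n)$ for $t-s\leq t_*$. Let $\mathbb D_n:=s_0+2^{-n}\mathbb N_0$, and let $\mathcal B$ be a centred ball of integer radius. By Markov's inequality and the Borel--Cantelli lemma, almost surely on $\Omega_0$ and for all large $n$,
\begin{equation*}
\int_{\mathcal B}|\nabla\phi^n_{s,t}(x)|^p\dd x\leq16^n\qquad\text{for all }s,t\in\mathbb D_n\text{ with }0\leq t-s\leq t_*.
\end{equation*}
By Morrey's inequality, these maps are $\rho$-H\"older continuous on $\mathcal B$ with constant $C_{\mathcal B}16^{n/p}$.

Fix a sample for which this holds for every $\mathcal B$, and let $Z$ be any solution to~\eqref{eq: frozen}. Let $s<t$ belong to $\bigcup_n\mathbb D_n$ with $t-s\leq t_*$, and let $(t_l)$ be the points of $\mathbb D_n\cap[s,t]$. Since $\|\xi-\xi^{(n)}\|_\infty\lesssim2^{-n\beta}$, the expansion~\eqref{eq: Euler} gives $|Z_{t_{l+1}}-\phi^n_{t_l,t_{l+1}}(Z_{t_l})|\lesssim2^{-2\beta n}$. Consequently,
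\begin{equation*}
|Z_t-\phi^n_{s,t}(Z_s)|\leq\sum_l\big|\phi^n_{t_{l+1},t}(Z_{t_{l+1}})-\phi^n_{t_{l+1},t}\big(\phi^n_{t_l,t_{l+1}}(Z_{t_l})\big)\big|\lesssim2^{n(1+4/p-2\beta\rho)}\to0.
\end{equation*}
Thus $Z_s$ determines $Z_t$, and uniqueness follows by iteration and continuity. Moreover, $Z_t$ is obtained from $Z_{s_0}$ by composing the maps $\limsup_n\phi^n_{u,u'}$ along any sufficiently fine dyadic partition of $[s_0,t]$. These maps are measurable functions of $\xi$ and $B|_{[0,t]}$, which proves adaptedness.
\end{proof}

\subsection{Continuity of the It\^o--Lyons map}

Theorem~\ref{thm: uniqueness} excludes anticipating solutions as well. It therefore yields stability under arbitrary perturbations of the data.

\begin{corollary}\label{cor: continuity}
Let $H\in[\frac34,1)$. Almost surely, the following holds. Whenever $(X^n,y^n,f^n,\gamma^n)$ converges to $(X,y,f,\gamma)$ as in Proposition~\ref{prop: existence}~(ii), every sequence of corresponding solutions converges uniformly to the solution to~\eqref{eq: main}.
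\end{corollary}

\begin{proof}
By Proposition~\ref{prop: existence}~(ii), the sequence is relatively compact and its limit points are solutions. By Theorem~\ref{thm: uniqueness}, there is only one.
\end{proof}

\begin{remark}\label{rem: Wong-Zakai}
If $X$ is Lipschitz continuous, so are all solutions and histories. Then~\eqref{eq: frozen} is an ordinary differential equation with Lipschitz coefficients, and~\eqref{eq: main} has a unique solution. In particular, the Wong--Zakai approximations, that is, the solutions driven by the piecewise linear interpolations of $X$ with mesh $T/n$, are well defined. By Corollary~\ref{cor: continuity}, they converge almost surely if $H\geq\frac34$. The null sets in this section may depend on $(y,f,\gamma)$.
\end{remark}

\section{Non-uniqueness below the critical index}\label{sec: ill-posed}

We now show that the range of $H$ in Theorem~\ref{thm: uniqueness} is optimal, already for scalar equations.

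\begin{assumption}\label{ass: scalar}
We have $k=d=\ell=1$ and $\inf\sigma>0$.
\end{assumption}

We write $\partial_z\sigma$ for the derivative in the delayed argument. For a weak solution and $s\in(0,T)$, let
\begin{equation*}
\cN_s:=\{a_s>0,\ \gamma'(Y_s)\,\partial_z\sigma(Y_s,Y_{a_s})\neq0\}.
\end{equation*}
On this event the delay reacts to the state, the diffusion coefficient reacts to the delayed value, and this value no longer belongs to the initial path.

\begin{theorem}\label{thm: non-uniqueness}
Let $H\in(\frac12,\frac34)$ and suppose that Assumption~\ref{ass: scalar} holds. Let $(Y,W)$ be a weak solution to~\eqref{eq: main} and $s\in(0,T)$.
\begin{itemize}
\item[(i)] On some filtered probability space there exist a copy of $(Y,W)$ and a second weak solution $(\tY,W)$ such that $Y=\tY$ on $[-r,s]$ and, almost surely on $\cN_s$, the paths $Y$ and $\tY$ agree on no interval $[s,s+t]$ with $t>0$.
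\item[(ii)] If $\P(\cN_s)>0$, then $(Y,W)$ is not a strong solution.
\end{itemize}
\end{theorem}

In the example~\eqref{eq: example} we have $\P(\cN_s)=1$ for $s>1$. In general, we obtain the following characterization.

\begin{corollary}\label{cor: dichotomy}
Let $H\in(\frac12,1)$ and $T>r$. Suppose that Assumption~\ref{ass: scalar} holds and that $\gamma'(x_*)\partial_z\sigma(x_*,z_*)\neq0$ for some $(x_*,z_*)$. Then each of the following statements is equivalent to $H\geq\frac34$:
\begin{itemize}
\item[(i)] almost surely, equation~\eqref{eq: main} has only one solution;
\item[(ii)] pathwise uniqueness holds;
\item[(iii)] there exists a strong solution;
\item[(iv)] the Wong--Zakai approximations converge uniformly in probability.
\end{itemize}
\end{corollary}

Both results rest on the fact that an arbitrarily small difference between two solutions quickly reaches a size which does not depend on it. Until the proof of Corollary~\ref{cor: dichotomy}, we work in the setting of Theorem~\ref{thm: non-uniqueness}, with $\xi$ the history of $Y$ at time $s$ and $Z=(Y,A)$.

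\begin{proposition}\label{prop: separation}
Let $0<t_0\leq\frac{r_0}2\wedge(T-s)$ and $\epsilon>0$. There exist $t_1\in(0,t_0)$ and $\rho>0$, which depend on $(Y,W)$ only through its law, such that
\begin{equation*}
\P\Big(\cN_s\cap\{Z_S\neq\tZ_S\}\cap\Big\{\sup_{[S,s+t_0]}|Z-\tZ|\leq\rho\Big\}\Big)\leq\epsilon
\end{equation*}
for every stopping time $S$ with values in $[s,s+t_1]$ and every adapted solution $\tZ=(\tY,\tA)$ to the frozen system~\eqref{eq: frozen} on $[S,s+t_0]$.
\end{proposition}

\subsection{The model equation}

We set
\begin{equation*}
\mu:=2H-\tfrac12<1,\qquad q:=\frac3{2-2\mu}=\frac3{3-4H}\geq3,\qquad N(u,\delta):=|u|^{1/(q-1)}\vee|\delta|^{1/q}.
\end{equation*}
The quantity $N$ is the natural time scale of~\eqref{eq: model} at the point $(U,D)=(u,\delta)$. As observed in~\cite{GLMNS17}, a change of space and time turns~\eqref{eq: model} into Brownian motion and its integral. We use this to construct a Lyapunov function which blows up at the origin.

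\begin{lemma}\label{lem: Lyapunov}
Let $\mathcal K\subset(\R\setminus\{0\})\times(0,\infty)$ be compact. For $(c,p)\in\mathcal K$, let
\begin{equation*}
\cL:=c\,u\,\partial_\delta+\tfrac p2|\delta|^{2\mu}\partial_u^2.
\end{equation*}
There exist $\theta>0$ and functions $V=V_{c,p}\colon\R^2\setminus\{0\}\to(0,\infty)$ such that $V$, $\partial_\delta V$, $\partial_uV$ and $\partial_u^2V$ are jointly continuous in $(c,p,u,\delta)$, and
\begin{equation*}
V(\lambda^{q-1}u,\lambda^q\delta)=\lambda^{1-q}V(u,\delta)\quad\text{for }\lambda>0,\qquad\cL V\leq-2\theta\,V/N.
\end{equation*}
\end{lemma}

\begin{proof}
In the variable $x:=p\,\delta|\delta|^{2\mu}/(c(1+2\mu))$ we have $\cL=p|\delta|^{2\mu}\cL_0$, where $\cL_0:=u\partial_x+\frac12\partial_u^2$. Kolmogorov's kernel
\begin{equation*}
G_t(x,u):=t^{-2}\exp\Big(-\frac{6(x+tu/2)^2}{t^3}-\frac{u^2}{2t}\Big)
\end{equation*}
satisfies $\partial_tG=\cL_0G$. Away from the origin, it vanishes with all derivatives to infinite order as $t\to0$. So $V_1:=\int_0^\infty t^{1/2}G_t\dd t$ is positive and smooth in $(x,u)\neq0$, and an integration by parts gives
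\begin{equation*}
\cL_0V_1=-\tfrac12\int_0^\infty t^{-1/2}G_t\dd t<0.
\end{equation*}
Moreover, $V_1(\lambda^3x,\lambda u)=\lambda^{-1}V_1(x,u)$. This is the required homogeneity, since $q(1+2\mu)=3(q-1)$. The function $V_2:=-c\,u\,\delta\,V_1^{(3q-2)/(q-1)}$ has the same homogeneity.

On the compact set $\mathcal K\times\{N=1\}$ we have $\cL V_1\leq0$, with equality only if $\delta=0$. At such points, $\cL V_2=-c^2u^2V_1^{(3q-2)/(q-1)}<0$. Hence, for small $\epsilon>0$, the function $V:=V_1+\epsilon V_2$ satisfies $V>0$ and $\cL V<0$ on this set. The claim follows by scaling.
\end{proof}

\subsection{The difference of two solutions}

Let $S$ and $\tZ$ be as in Proposition~\ref{prop: separation}. Write $g(x,\alpha):=f(x,\xi(\alpha))$ and $g^\sigma(x,\alpha):=\sigma(x,\xi(\alpha))$, with Littlewood--Paley blocks $g_j$ and $g^\sigma_j$ in the variable $\alpha$. We remove the Lipschitz part of the equation by variation of constants. Let $\cE>0$ solve
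\begin{equation}\label{eq: E}
\d\cE=\cE\Big(\int_0^1\partial_xg\big(\tY+\tau(Y-\tY),\tA\big)\dd\tau\Big)\dd X,\qquad\cE_S=1.
\end{equation}
Then $U:=(Y-\tY)/\cE$ and $D:=A-\tA$ satisfy
\begin{equation}\label{eq: difference}
\d U_t=\cE_t^{-1}\big(g(Y_t,A_t)-g(Y_t,A_t-D_t)\big)\dd X_t,\qquad\d D_t=c_tU_t\dd t,
\end{equation}
where $c_t:=\cE_t\int_0^1\gamma'(\tY_t+\tau(Y_t-\tY_t))\dd\tau$.

The kernel $K_\delta(x):=K(x)-K(x+\delta)$ is integrable, has integral zero, and is $O(x^{\nu-2})$ at infinity. Since $\nu<\frac14$, scaling gives
\begin{equation}\label{eq: kernel moment}
\int_\R|K_\delta(x)|\,|x|^{3/4}\dd x\lesssim|\delta|^{\nu+3/4},\qquad\text{where}\quad\nu+\tfrac34>\mu.
\end{equation}
We will compare $U$ with the continuous local martingale $M:=\int_S^\cdot\Phi_u\dd W_u$, where
\begin{equation*}
\Phi_u:=\cE_u^{-1}\gamma(Y_u)^{-\nu}\int_\R K_{D_u}(x)\,(g^\sigma-g^\sigma_0)(Y_u,A_u+x)\dd x.
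\end{equation*}
Note that $\Phi$ is adapted, because $\xi$ is $\cF_s$-measurable. Its size is governed by the Gaussian process $\hB_t:=\int_\R(K(x-t)-K(x))B_x\dd x$, which is well defined since $|B_x|=O(|x|^{3/4})$ at infinity. We have
\begin{equation}\label{eq: B hat}
\hB_t-\hB_{t-\delta}=\int_\R K_\delta(x)B_{t,t+x}\dd x.
\end{equation}
Thus $\hB$ has stationary increments and is self-similar with index $\nu+H=\mu$. Also $\hat c:=\E[\hB_1^2]>0$, since the spectral density of $B$ is positive and $K_1\neq0$. So $\hB$ is a fractional Brownian motion with Hurst index $\mu$.

Let $\sigma_t:=\sigma(Y_t,Y_{a_t})$. On $\cN_s$ we define the $\cF_s$-measurable random variables
\begin{equation*}
c:=\gamma'(Y_s)\neq0,\qquad p:=\hat c\,\gamma(Y_s)^{-2\nu}\gamma(Y_{a_s})^{-2H}\,\partial_z\sigma(Y_s,Y_{a_s})^2\,\sigma_{a_s}^2>0.
\end{equation*}

Next we choose exponents. The inequalities $H<3H-1$ and $q(2-3H)<2-H$ both hold because $H>\frac12$. Hence there is $\vartheta\in[H,1]$ with $\vartheta<3H-1$ and $q(1-\vartheta)<2-H$. We then take $\beta\in(\frac12,H)$ and $\kappa>0$ such that
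\begin{equation}\label{eq: exponents}
\kappa<H+\beta-1,\qquad\vartheta+\kappa<H+2\beta-1,\qquad(q+\tfrac14)(\mu-\kappa)>q\mu.
\end{equation}
Finally, we fix an event $\Omega_0\subset\cN_s$, determined by $(Y,W)$, with $\P(\cN_s\setminus\Omega_0)\leq\epsilon/2$ and the following properties. On $\Omega_0$, the pair $(c,p)$ lies in a compact set $\mathcal K$ as in Lemma~\ref{lem: Lyapunov}, and $a_s$ is bounded away from zero. Moreover, the quantities $\|X\|_\beta$, $\|\hB\|_{\mu-\kappa,[-1,T+1]}$ and $\sup_x|B_x|/(1+|x|^{3/4})$, as well as the random constants in Proposition~\ref{prop: transfer} and Lemma~\ref{lem: LLN}, are bounded on $\Omega_0$. By Proposition~\ref{prop: existence}, so are the $\beta$-H\"older seminorms of $\xi$, $Y$, $\tY$ and $\cE^{\pm1}$, uniformly in $S$ and $\tZ$. Constants may depend on all these bounds.

For a given value of $N$, we abbreviate
\begin{equation}\label{eq: scales}
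w:=N^{q-1},\quad m:=N^q,\quad h:=N^{5/4},\qquad\text{so that}\quad wh=mN^{1/4},\quad m^{2\mu}h=w^2N^{1/4}.
\end{equation}
The next lemma shows that $(U,D)$ follows the model equation on time steps of length $h$.

\begin{lemma}\label{lem: one step}
For every $\eta\in(0,1)$ there exist $t_1\in(0,t_0/3]$ and $N_*>0$, independent of $S$ and $\tZ$, such that the following holds almost surely on $\Omega_0$. Let $S\leq t\leq t'\leq s+3t_1$ and $N:=N(U_t,D_t)\in(0,N_*]$. Suppose that $t'-t\leq h$ and $|U|\leq2w$ on $[t,t']$. Then $|c_u-c|\leq\eta$ for $u\in[t,t']$, and
\begin{equation*}
|U_{t,t'}-M_{t,t'}|\leq\eta\,wN^{1/4},\qquad\big|\langle M\rangle_{t,t'}-p|D_t|^{2\mu}(t'-t)\big|\leq\eta\,w^2N^{1/4}.
\end{equation*}
\end{lemma}

\begin{proof}
The symbol $o(\cdot)$ refers to $N\to0$ and is uniform on $\Omega_0$. For $u\in[t,t']$ we have $|c_u-c|\lesssim t_1^\beta+w$, which gives the first claim. Moreover, $|\dot D|\lesssim w=m/N$. Hence $|D_{t,u}|\lesssim mN^{1/4}$, and $|D_u|\leq2m$ for small $N$.

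\emph{Step~1: The remainder.} Let
\begin{equation*}
\psi^j_u(\alpha):=\cE_u^{-1}\big(g_j(Y_u,\alpha)-g_j(Y_u,\alpha-D_u)\big).
\end{equation*}
Then $U_{t,t'}=\sum_{j\geq0}\int_t^{t'}\psi^j_u(A_u)\dd X_u$, as the partial sums of the integrands converge uniformly with bounded $\beta$-H\"older seminorms. For $j\geq1$, the components of $\psi^j_u$ lie in $E_\lambda$ with $\lambda:=2^j$. For $\varphi\in E_\lambda$ we have
\begin{equation*}
\cI\big(\varphi-\varphi(\cdot-\delta)\big)(\alpha)=\int_\R K_\delta(x)\varphi(\alpha+x)\dd x.
\end{equation*}
Therefore the $\d W$-integrands which Proposition~\ref{prop: transfer} associates with the $\sigma$-components of $\psi^j$, $j\geq1$, sum uniformly to $\Phi$. The corresponding integrals thus sum to $M$, uniformly in probability, and hence almost surely along a subsequence.

We have $\|g_j\|_\infty+\|\partial_xg_j\|_\infty\lesssim\lambda^{-\beta}$. So the size of $\psi^j$, and its H\"older seminorm due to $Y$ and $\cE$, are at most $C\lambda^{-\beta}(1\wedge\lambda m)$. Over a time $x\leq h\leq N$, the motion of $D$ changes $\psi^j$ by at most $C\lambda^{-\beta}(1\wedge\lambda mx/N)$. Thus, on $[t,t']$,
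\begin{equation*}
[\psi^j]_\beta\lesssim\lambda^{-\beta}N^{-\beta}(\lambda m)^{\tau}\qquad\text{for every }\tau\in[\beta,1].
\end{equation*}
We apply Proposition~\ref{prop: transfer}, with $\tau=1$ in the first term of its bound and $\tau=\vartheta$ in the second. Both series in $j$ converge by~\eqref{eq: exponents}. The term $j=0$ is $O(mN^{-\beta})$ by~\eqref{eq: Young}, since $g_0$ is smooth in $\alpha$. As $wN^{1/4}=mN^{-3/4}=hmN^{-2}$, we arrive at
\begin{equation*}
|U_{t,t'}-M_{t,t'}|\lesssim N^{-H}(m+hm^\vartheta)=wN^{1/4}\big(N^{3/4-H}+N^{2-H-q(1-\vartheta)}\big)=o(wN^{1/4}).
\end{equation*}

\emph{Step~2: The quadratic variation.} Let $u\in[t,t']$ and $\bar\gamma_u:=\gamma(Y_{a_u})$. The time $a_u=\Theta^{-1}(A_u)$ lies in $[a_s,s-r_0/2]$. For $|x|$ below a small constant, we therefore have $\xi(A_u+x)=Y_{a'}$ for some $a'\in[0,s]$, and
\begin{equation}\label{eq: local expansion}
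a'=a_u+x/\bar\gamma_u+O(|x|^{1+\beta}),\qquad Y_{a_u,a'}=\sigma_{a_u}B_{a_u,a'}+O(|x|^{3/4}).
\end{equation}
Since $\beta(1+\beta)>\frac34$, Taylor's formula yields
\begin{equation}\label{eq: tangent}
g^\sigma(Y_u,A_u+x)-g^\sigma(Y_u,A_u)=\partial_z\sigma(Y_u,Y_{a_u})\,\sigma_{a_u}\,B_{a_u,a_u+x/\bar\gamma_u}+O(|x|^{3/4}).
\end{equation}
This remains true for all $x\in\R$, because $g^\sigma$ is bounded and $|B_x|\lesssim1+|x|^{3/4}$. The increments of $g^\sigma_0$ are $O(|x|^{3/4})$ as well. We integrate against $K_{D_u}$ and use~\eqref{eq: kernel moment} and~\eqref{eq: B hat} to obtain
\begin{equation}\label{eq: Phi}
\Phi_u=C_u\big(\hB_{a_u}-\hB_{a_u-D_u/\bar\gamma_u}\big)+o(m^\mu),\qquad C_u:=\cE_u^{-1}\Big(\frac{\bar\gamma_u}{\gamma(Y_u)}\Big)^\nu\partial_z\sigma(Y_u,Y_{a_u})\,\sigma_{a_u}.
\end{equation}
With $\delta:=D_t/\bar\gamma_t$, we have $|D_u/\bar\gamma_u-\delta|\lesssim mN^{1/4}$. By the last inequality in~\eqref{eq: exponents}, replacing $D_u/\bar\gamma_u$ by $\delta$ in~\eqref{eq: Phi} costs another error $o(m^\mu)$.

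The quantities $C_u$, $\dot a_u$ and $\bar\gamma_t$ differ from their values at time $s$, taken with $\cE=1$, by factors $1+O(t_1^\beta)$. We substitute $a=a_u$ and apply Lemma~\ref{lem: LLN}, which is possible since $\sqrt m\leq h$. This gives
\begin{equation*}
\int_t^{t'}C_u^2\big(\hB_{a_u}-\hB_{a_u-\delta}\big)^2\dd u=\big(1+O(t_1^\beta)\big)\,p|D_t|^{2\mu}(t'-t)+o(m^{2\mu}h).
\end{equation*}
By the triangle inequality in $L^2([t,t'])$, the same formula holds for $\langle M\rangle_{t,t'}$. In view of~\eqref{eq: scales}, it remains to choose $t_1$ and $N_*$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: separation}]
Let $V=V_{c,p}$ and $\theta$ be given by Lemma~\ref{lem: Lyapunov}. We will fix $\eta$ in Step~2, depending only on $\mathcal K$. Let $t_1$ and $N_*$ be given by Lemma~\ref{lem: one step}, and let $\lambda\leq N_*\wedge t_1\wedge1$ be small.

\emph{Step~1: A sequence of time steps.} We define stopping times recursively, starting with $S_0:=S$, and write $N_n:=N(U_{S_n},D_{S_n})$. Step $n$ is called \emph{active} if $\cN_s$ occurs, $(c,p)\in\mathcal K$, all earlier steps were active and regular in the sense defined below, $0<N_n\leq\lambda$, and $S_n<S+t_1$. Let $I_n$ be the indicator of this event, which belongs to $\cF_{S_n}$, and set
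\begin{equation*}
h_n:=N_n^{5/4},\qquad S_{n+1}:=S_n+I_nh_n\leq s+3t_1.
\end{equation*}

Consider an active step, with the notation~\eqref{eq: scales} for $N=N_n$. Stop $M_{S_n,\cdot}$ when its modulus reaches $wN^{1/16}$, when its quadratic variation reaches $(p+2)w^2N^{1/4}$, or at time $S_{n+1}$, whichever comes first. Let $\bar M$ be its final value and $\bar Q$ its final quadratic variation. The step is \emph{exceptional} if $|\bar M|=wN^{1/16}$. By the exponential martingale inequality, for small $\lambda$,
\begin{equation}\label{eq: exceptional}
\P(\text{step $n$ is exceptional}\,|\,\cF_{S_n})\leq2\exp\Big(-\frac{N^{-1/8}}{2(p+2)}\Big)\leq h_n.
\end{equation}
The step is \emph{regular} if
\begin{equation}\label{eq: regular}
\begin{gathered}
|U_{S_n,S_{n+1}}-\bar M|\leq\eta\,wN^{1/4},\qquad\big|\bar Q-p|D_{S_n}|^{2\mu}h\big|\leq\eta\,w^2N^{1/4},\\
|D_{S_n,S_{n+1}}-c\,U_{S_n}h|\leq3\eta\,mN^{1/4}.
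\end{gathered}
\end{equation}

On $\Omega_0$, an active step which is not exceptional is regular. Indeed, as long as the martingale has not been stopped and $|U|\leq2w$, Lemma~\ref{lem: one step} gives $|U_{S_n,\cdot}|\leq2wN^{1/16}<w$ and $\langle M\rangle_{S_n,\cdot}\leq(p+1)w^2N^{1/4}$. So neither $|U|$ nor the quadratic variation reaches its bound, and the lemma applies on all of $[S_n,S_{n+1}]$. Together with $\dot D_u=c_uU_u$, it yields~\eqref{eq: regular}.

\emph{Step~2: A supermartingale.} We evaluate $V$ and its derivatives at $(U_{S_n},D_{S_n})$. By homogeneity,
\begin{equation*}
w^{-1}\lesssim V\lesssim w^{-1},\qquad w|\partial_uV|+w^2|\partial_u^2V|+m|\partial_\delta V|\lesssim V.
\end{equation*}
In a regular step, $U/w$ and $D/m$ change by $O(N^{1/16})$, so that $N_{n+1}>0$. We expand $V$ to second order in $u$ and to first order in $\delta$, using the uniform continuity of its derivatives near $\{N=1\}$. For $\lambda$ small in terms of $\eta$, it follows from~\eqref{eq: regular} that $V(U_{S_{n+1}},D_{S_{n+1}})\leq\Xi$, where
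\begin{equation*}
\Xi:=V+\partial_uV\,\bar M+\tfrac12\partial_u^2V\,(\bar M^2-\bar Q)+h\,\cL V+C\eta\,V\big(N^{1/4}+\bar M^2/w^2\big)
\end{equation*}
and $C$ depends only on $\mathcal K$. Whether the step is regular or not, $\Xi=V(1+O(N^{1/16}))$ is nonnegative. Conditionally on $\cF_{S_n}$, both $\bar M$ and $\bar M^2-\bar Q$ are centred. Moreover, $\bar Q\leq(p+2)w^2N^{1/4}$ and $h\cL V\leq-2\theta N^{1/4}V$. Hence we can fix $\eta$ such that $V^{(n)}:=I_nV(U_{S_n},D_{S_n})$, read as zero if $I_n=0$, satisfies
\begin{equation}\label{eq: supermartingale}
\E[V^{(n+1)}\,|\,\cF_{S_n}]\leq V^{(n)}-\theta\,V^{(n)}h_n/N_n.
\end{equation}

\emph{Step~3: Conclusion.} Conditionally on $\cF_S$, the sequence $(V^{(n)})$ is a nonnegative supermartingale, so it is almost surely bounded. Thus $N_n$ stays away from zero along the active steps, and there are only finitely many of them.

Let $\lambda_i:=2^{-i}\lambda$. We apply~\eqref{eq: supermartingale} from the first active step with $N_n\in(\lambda_{i+1},\lambda_i]$ onwards. At all active steps with $N_n$ in this range, $V^{(n)}$ is comparable to $\lambda_i^{1-q}$. This gives
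\begin{equation*}
\E\Big[\sum_nI_nh_n\1_{\{\lambda_{i+1}<N_n\leq\lambda_i\}}\Big]\lesssim\lambda_i,\qquad\text{and therefore}\qquad\E\Big[\sum_nI_nh_n\Big]\lesssim\lambda.
\end{equation*}
By~\eqref{eq: exceptional}, the probability that some active step is exceptional is also at most $C\lambda$.

Choose $\rho$ so small that, on $\Omega_0$, the bound $|Z-\tZ|\leq\rho$ implies $N(U,D)\leq\lambda$. Suppose that $\Omega_0$ and the event in the proposition occur, and that no active step is exceptional. Then all active steps are regular, and the steps remain active until $S_n\geq S+t_1$. This means that $\sum_nI_nh_n\geq t_1$. So the probability in the proposition is at most $\epsilon/2+C\lambda(1+1/t_1)$, which is at most $\epsilon$ for small $\lambda$.
\end{proof}

\subsection{Absence of uniqueness and of strong solutions}

As in~\cite{Bar82}, a second solution is obtained as a limit of perturbed ones. To rule out strong solutions, we perturb the noise instead.

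\begin{proof}[Proof of Theorem~\ref{thm: non-uniqueness}]
\emph{(i)} For $n\geq2$, consider~\eqref{eq: main} on $[s,T]$ with past $Y|_{[-r,s]}$ and with the threshold $1$ replaced by $1-1/n$. We carry out the construction in the proof of Proposition~\ref{prop: existence}~(iii) from time $s$ on, jointly with $(Y,W)$. This gives an adapted solution $\tY^n$ on a filtered space which also carries a copy of $(Y,W)$. On $[s,s+t_0]$ it yields a solution $\tZ^n$ to~\eqref{eq: frozen} with $\tZ^n_s=Z_s+(0,1/n)$.

By the same compactness argument, $(Y,\tY^n,W,B)$ converges in law along a subsequence to some $(Y,\tY,W,B)$, where $(Y,W)$ and $(\tY,W)$ are weak solutions to~\eqref{eq: main} for the joint filtration. Fix $t_0$ and $\epsilon$. By Proposition~\ref{prop: separation} with $S=s$, there is $\rho'>0$ such that, for all large $n$,
\begin{equation*}
\P\Big(\cN_s\cap\Big\{\sup_{[s,s+t_0]}|Y-\tY^n|<\rho'\Big\}\Big)\leq\epsilon.
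\end{equation*}
This event is given by an open set of paths, so the bound also holds for $\tY$. As $\epsilon$ and $t_0$ can be taken arbitrarily small, (i) follows.

\emph{(ii)} Suppose that $Y=\Psi(W)$ is a strong solution, with $\Psi$ a measurable map on $C((-\infty,T];\R)$. Fix $t_0$ and $\epsilon$, and let $t_1$ and $\rho$ be given by Proposition~\ref{prop: separation}. For $\zeta>0$ and $t\in[s,T]$, let
\begin{equation}\label{eq: shift}
e^t_u:=\frac{(u-s)^{-\nu}\1_{\{u>s\}}-(u-t)^{-\nu}\1_{\{u>t\}}}{\Gamma(1-\nu)},\qquad W^t:=W+\zeta\int_{-\infty}^\cdot e^t_u\dd u.
\end{equation}
The functions $e^t$ are uniformly bounded in $L^2([s,T])$, and $K*e^t=\1_{(s,t]}$ almost everywhere. By~\eqref{eq: MvN} and the Cameron--Martin theorem, $Y^t:=\Psi(W^t)$ almost surely solves~\eqref{eq: main} with $\d B$ replaced by $\d B+\zeta\1_{(s,t]}\dd u$. It is adapted, and it agrees with $Y$ up to time $s$ and with $Y^T$ up to time $t$.

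Since $\sigma>0$, the paths $Y$ and $Y^T$ almost surely do not agree on $[s,s+t_1]$. So there is a finite subset of this interval on which they differ somewhere with probability at least $1-\epsilon$. Let $S$ be the first point of this set at which they differ, or its last point if there is none. Then $S$ is a stopping time with finitely many values, and $\tY:=Y^S$ is adapted. It yields a solution $\tZ$ to~\eqref{eq: frozen} on $[S,s+t_0]$ with $\P(Z_S=\tZ_S)\leq\epsilon$.

On the other hand, $\sup_{u\leq T}|W^S_u-W_u|\lesssim\zeta$. By Girsanov's theorem, the laws of $W^S$ and $W$ have total variation distance $O(\zeta)$. Both bounds are uniform in $S$. By Lusin's theorem, $\Psi$ is uniformly continuous on a compact set of Wiener measure at least $1-\epsilon$. Hence, for small $\zeta$, we have $\sup_{[S,s+t_0]}|Z-\tZ|\leq\rho$ with probability at least $1-3\epsilon$. Proposition~\ref{prop: separation} now gives $\P(\cN_s)\leq5\epsilon$, and $\epsilon$ was arbitrary.
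\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: dichotomy}]
For $H\geq\frac34$, all four statements follow from Theorem~\ref{thm: uniqueness} and Remark~\ref{rem: Wong-Zakai}. Clearly (i) implies (ii). Also (iv) implies (iii), because the limit is adapted and, by Proposition~\ref{prop: existence}~(ii), a solution. By Proposition~\ref{prop: existence}~(iii) and Theorem~\ref{thm: non-uniqueness}, it therefore suffices to show that $\P(\cN_s)>0$ for $s\in(r,T)$ and every weak solution.

Choose a Lipschitz path $\varphi$ on $[-r,T]$ which extends $y$, equals $z_*$ on $[s-r,s-r_0]$, and satisfies $\varphi_s=x_*$. The conditions defining $\cN_s$ hold in a uniform neighbourhood of $\varphi$. Since $\inf\sigma>0$, the path $\varphi$ solves~\eqref{eq: main} with $B$ replaced by a suitable Lipschitz path $B^*$, and it is the only solution by Remark~\ref{rem: Wong-Zakai}. Fix $\beta\in(\frac12,H)$. By Proposition~\ref{prop: existence}~(ii), all solutions lie in the above neighbourhood if $\|B-B^*\|_\beta$ is small enough. This has positive probability, as the support of $B$ in the $\beta$-H\"older topology contains the smooth paths starting at zero, and hence the Lipschitz ones.
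\end{proof}

\section{Application to It\^o equations with threshold delay}\label{sec: Ito}

We finally consider $H=\frac12$, where $B=W$ and~\eqref{eq: main} is understood in the It\^o sense. With a constant delay, this equation is a random rough differential equation by~\cite[Section~4]{KNP25}. The next theorem shows that no such representation exists for threshold delays.

\begin{theorem}\label{thm: Ito}
Let $H=\frac12$ and suppose that Assumption~\ref{ass: scalar} holds. Then~\eqref{eq: main} has a weak solution, and both assertions of Theorem~\ref{thm: non-uniqueness} are valid. If $T>r$ and $\gamma'(x)\partial_z\sigma(x,z)\not\equiv0$, then pathwise uniqueness fails and there is no strong solution.
\end{theorem}

\begin{proof}
Now $\nu=0$, $\mu=\frac12$, $q=3$, and we take $\hB:=W$. We fix $\beta<\frac12$ with $\beta(1+\beta)\geq\frac23$ and go through the places where $H>\frac12$ was used.

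\emph{Step~1: Compactness.} The processes $Y$, $\tY$, $\log\cE$ and the approximations $Y^n$ are It\^o processes with uniformly bounded coefficients. By Kolmogorov's criterion, all moments of their $\beta$-H\"older seminorms are uniformly bounded. This gives the tightness needed in Proposition~\ref{prop: existence}~(iii) and Theorem~\ref{thm: non-uniqueness}~(i). The It\^o integrals converge along with their adapted, uniformly convergent integrands by~\cite[Theorem~2.2]{KP91}.

Furthermore, $\|\sigma_\cdot\|_\beta\lesssim1+\|Y\|_\beta$. The Burkholder--Davis--Gundy inequality and Kolmogorov's criterion for iterated integrals, see~\cite[Theorem~3.1]{FH20}, then give $|Y_{a,a'}-\sigma_aW_{a,a'}|\leq C|a'-a|^{2/3}$ on $[0,T]$, with an almost surely finite $C$. We include bounds on this constant and on the above seminorms in the definition of $\Omega_0$, in place of the bound on $\Lambda$. The event $\Omega_0$ now depends on $S$ and $\tZ$, but the bounds can be chosen independently of them.

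\emph{Step~2: The local estimate.} We read~\eqref{eq: E} as an It\^o equation. By It\^o's formula, $\d U=\Phi\dd W+\Phi'\dd t$, where
\begin{equation*}
\Phi_u:=\cE_u^{-1}\big(g^\sigma(Y_u,A_u)-g^\sigma(Y_u,A_u-D_u)\big),
\end{equation*}
and $|\Phi'_u|\lesssim|D_u|^\beta$ on $\Omega_0$. With $M:=\int_S^\cdot\Phi\dd W$, we get $|U_{t,t'}-M_{t,t'}|\lesssim hm^\beta=o(wN^{1/4})$, because $wN^{1/4}=hm^{1/3}$. This replaces Step~1 in the proof of Lemma~\ref{lem: one step}. By Step~1 above, \eqref{eq: local expansion} and~\eqref{eq: tangent} hold for small $x$ with the exponent $\frac23$ instead of $\frac34$. Taking $x=-D_u$ gives~\eqref{eq: Phi}. The rest of the proof of Lemma~\ref{lem: one step} is unchanged.

\emph{Step~3: Conclusion.} Lemma~\ref{lem: Lyapunov} holds for $\mu=\frac12$, so the proofs of Proposition~\ref{prop: separation} and Theorem~\ref{thm: non-uniqueness} apply, with $e^t=\1_{(s,t]}$ in~\eqref{eq: shift}. An It\^o process with bounded coefficients and diffusion coefficient bounded away from zero stays uniformly close to any given continuous path with the same starting point with positive probability, see~\cite[Theorem~I.8.5]{Bas98}. Applying this to the path $\varphi$ from the proof of Corollary~\ref{cor: dichotomy} gives $\P(\cN_s)>0$ for $s\in(r,T)$.
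\end{proof}

\begin{remark}
The classical time change for threshold delays, see~\cite{Smi93}, turns the It\^o equation into one with constant delay for $Y\circ\Theta^{-1}$. Its driving Brownian motion is $\alpha\mapsto\int_0^{\Theta^{-1}(\alpha)}\sqrt{\gamma(Y_u)}\dd W_u$, and the solution is a function of this process. Theorem~\ref{thm: Ito} shows that the time change cannot be recovered from $W$ in a non-anticipative way.
\end{remark}

\appendix
\section{Local estimates for fractional Brownian motion}\label{sec: appendix}

To prove Proposition~\ref{prop: transfer}, we split $B$ into a part generated by the recent past and a smooth part. A splitting of this kind is also used in~\cite{HL20}.

\begin{proof}[Proof of Proposition~\ref{prop: transfer}]
We may assume that $d=1$ and $[\psi]_\beta=1$. Extend $\psi$ and $v$ to $\R$ by their boundary values, and extend $A$ accordingly. Then $G_u:=\psi_u(A_u)$ satisfies $|G|\leq1$ and $\|G\|_\beta\lesssim\lambda^\beta$. Fix $0<\epsilon<\min\{\beta-\frac12,1-H,\frac\kappa4\}$ and an integer $n\geq2/\epsilon$, and set $L:=\lambda^{\epsilon-1}$. Implicit constants may depend on the almost surely finite random variable
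\begin{equation*}
\sup\Big\{\frac{|W_{u,u+x}|}{|x|^{1/2-\epsilon}\vee|x|^{1/2+\epsilon}}\,:\,|u|\leq T+nR+1,\ x\neq0\Big\}.
\end{equation*}

Let $\chi$ be smooth with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Write $K=K^\flat+K^\sharp$ with $K^\flat:=\chi(\cdot/L)K$. By~\eqref{eq: MvN} and the stochastic Fubini theorem,
\begin{equation*}
B_{u,u'}=\int_0^LK^\flat(x)W_{u-x,u'-x}\dd x+\int_u^{u'}\zeta_x\dd x,\qquad\zeta_u:=\int_\R K^\sharp(u-x)\dd W_x.
\end{equation*}
The process $\zeta$ is smooth. Integration by parts gives, for $0\leq l\leq n$ and $u\in[0,T+nR]$,
\begin{equation}\label{eq: smooth part}
|\partial^l\zeta_u|=\Big|\int_{L/2}^\infty\partial^{l+1}K^\sharp(x)\,(W_{u-x}-W_u)\dd x\Big|\lesssim L^{H-1-l-\epsilon}\leq\lambda^{1-H+\epsilon}L^{-l}.
\end{equation}

\emph{Step~1: The smooth part.} The symbol $1-e^{-i\omega/\lambda}$ does not vanish for $\lambda/2\leq|\omega|\leq2\lambda$. Hence
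\begin{equation*}
\psi_u(\alpha)=\sum_{l=0}^n(-1)^l\binom nl\varphi_u(\alpha-l/\lambda)\qquad\text{for some $\varphi$ with }[\varphi]_\beta\lesssim1.
\end{equation*}
We substitute $\alpha=A_u$ and shift $\alpha$ by $l/\lambda$ in the $l$-th term. With $u_l:=A^{-1}(\alpha+l/\lambda)$, this gives
\begin{equation*}
\int_s^tG_u\zeta_u\dd u=\int_{A_s}^{A_t}\sum_{l=0}^n(-1)^l\binom nl\frac{\varphi_{u_l}(\alpha)}{v_{u_l}}\,\zeta_{u_l}\dd\alpha+O(\lambda^{-1}\|\zeta\|_\infty).
\end{equation*}
Here $u_l=u_0+l/(\lambda v_{u_0})+O(\lambda^{-1-\beta})$. We replace $\varphi_{u_l}/v_{u_l}$ by its value at $u_0$, and $\zeta_{u_l}$ by the value of $\zeta$ at $u_0+l/(\lambda v_{u_0})$. What remains is an $n$-th difference of $\zeta$. So the sum is bounded by a multiple of
\begin{equation*}
\lambda^{-\beta}\|\zeta\|_\infty+\lambda^{-1-\beta}\|\partial\zeta\|_\infty+\lambda^{-n}\|\partial^n\zeta\|_\infty\lesssim\lambda^{1-H-\beta+\epsilon},
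\end{equation*}
by~\eqref{eq: smooth part}. Thus $\int_s^tG_u\zeta_u\dd u$ satisfies the asserted bound. The same computation with $\zeta\equiv1$ bounds $\int_s^tG_u\dd u$.

\emph{Step~2: The rough part.} Since $\beta+\frac12-\epsilon>1$, Riemann sums against $W_{\cdot-x}$ converge uniformly in $x$. The remaining part of $\int_s^tG\dd B$ therefore equals
\begin{equation*}
\int_0^LK^\flat(x)\int_{s-x}^{t-x}G_{u+x}\dd W_u\dd x.
\end{equation*}
We have $\int|K^\flat|\lesssim L^\nu$. By~\eqref{eq: Young}, replacing the inner limits by $s$ and $t$ causes an error of order $L^\nu L^{1/2-\epsilon}(\lambda L)^\beta\leq\lambda^{-H+3\epsilon}$.

Next we replace $G_{u+x}$ by $\psi_u(A_u+xv_u)$. Let $\rho_u:=\int_0^xv_{u,u+x'}\dd x'$, so that $|\rho|\lesssim L^{1+\beta}$ and $\|\rho\|_\beta\lesssim L$. The difference of the two integrands is
\begin{equation*}
e_u:=(\psi_{u+x}-\psi_u)(A_{u+x})+\rho_u\int_0^1\partial\psi_u(A_{u+x}-\tau\rho_u)\dd\tau.
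\end{equation*}
The bounds for derivatives in $E_\lambda$ give $|e|\lesssim(\lambda L)L^\beta$ and
\begin{equation*}
\|e\|_\beta\lesssim1+(\lambda L)^\beta+\lambda L+\lambda L^{1+\beta}(\lambda^\beta+\lambda L)\lesssim(\lambda L)^2=\lambda^{2\epsilon}.
\end{equation*}
We apply~\eqref{eq: Young} on at most $1+(t-s)/L$ intervals of length at most $L$. The error of this replacement is thus of order
\begin{equation*}
L^\nu\lambda^{2\epsilon}L^{\beta+1/2-\epsilon}\Big(1+\frac{t-s}L\Big)\leq\lambda^{4\epsilon}\big(\lambda^{-H}+(t-s)\lambda^{1-H-\beta}\big).
\end{equation*}

\emph{Step~3: The main term.} We are left with the integral against $\d W_u$ of
\begin{equation*}
\int_0^LK^\flat(x)\psi_u(A_u+xv_u)\dd x=v_u^{-\nu}\,\cI\psi_u(A_u)-\int_0^\infty K^\sharp(x)\psi_u(A_u+xv_u)\dd x.
\end{equation*}
After $n$ integrations by parts, the last integral equals
\begin{equation*}
(-v_u)^{-n}\int_{L/2}^\infty\partial^nK^\sharp(x)\,\partial^{-n}\psi_u(A_u+xv_u)\dd x.
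\end{equation*}
As $\int|\partial^nK^\sharp(x)|(1+x)\dd x\lesssim L^{\nu-n}$, its supremum and its $\beta$-H\"older seminorm in $u$ are of order $\lambda(\lambda L)^{-n}\leq\lambda^{-1}$. By~\eqref{eq: Young}, so is its integral against $W$.
\end{proof}

The following law of large numbers was used in the proof of Lemma~\ref{lem: one step}.

\begin{lemma}\label{lem: LLN}
Let $\hB$ be a fractional Brownian motion with Hurst index $\mu\in[\frac12,1)$ and $\E[\hB_1^2]=\hat c$. There exist $\varsigma>0$ and an almost surely finite random variable $\widehat\Lambda$ such that
\begin{equation*}
\Big|\int_t^{t'}(\hB_u-\hB_{u-\delta})^2\dd u-\hat c\,|\delta|^{2\mu}(t'-t)\Big|\leq\widehat\Lambda\,m^{2\mu+\varsigma}h
\end{equation*}
whenever $0<m\leq1$, $|\delta|\leq m$, $\sqrt m\leq h\leq1$, and $0\leq t\leq t'\leq T\wedge(t+h)$.
\end{lemma}

\begin{proof}
Let $4\varsigma:=\min\{2-2\mu,\frac14\}$, and denote the expression inside the modulus by $Q(\delta,t,t')$. Two increments of length $|\delta|$ whose starting points have distance $x$ have covariance of order at most
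\begin{equation*}
|\delta|^{2\mu}\big(1\wedge|\delta/x|^{2-2\mu}\big)\leq|\delta|^{2\mu}|\delta/x|^{4\varsigma}.
\end{equation*}
The variable $Q$ belongs to the second Wiener chaos, on which all $L^p$-norms are equivalent. Hence, for every $p<\infty$,
\begin{equation*}
\|Q(\delta,t,t')\|_{L^p}\lesssim_p m^{2\mu}h\,(m/h)^{4\varsigma}\leq m^{2\mu+2\varsigma}h.
\end{equation*}
It suffices to consider dyadic $m$ and $h$. For given $m$, let $(\delta,t,t')$ range over a grid of mesh $m^{12}$. There are only polynomially many choices in $1/m$. So Markov's inequality with large $p$ and the Borel--Cantelli lemma give the bound on these grids. Since $\hB$ is locally $\frac13$-H\"older continuous, moving to a neighbouring grid point changes $Q$ by at most a random multiple of $m^4\leq m^{2\mu+\varsigma}h$.
\end{proof}

\end{document}
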